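\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{principle}{Heuristic principle}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Green lines and the Martin boundary]{Gradient lines of Green's functions and the Martin boundary of arbitrary Euclidean domains}
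\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine where the trajectories of the gradient of a Green's function end. In every domain of $\RR^n$ that has a Green's function, and on every hyperbolic Riemann surface of finite genus, almost every trajectory issuing from the pole converges to a minimal point of the Martin boundary, and the limit is distributed according to harmonic measure. This solves the Brelot--Choquet problem for these spaces, with no hypothesis on the regularity of the boundary or on the number of ends. The proof rests on a summability estimate for the scales at which two subharmonic functions with disjoint positivity sets do not resemble the positive and negative parts of a harmonic function.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a domain of $\RR^n$, $n\geq2$, or an open Riemann surface (in which case $n=2$), and suppose that it carries a positive Green's function. We denote the minimal one by $\cG$, so that
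\[
\Delta\,\cG(\cdot,y)=-\delta_y\,.
\]
We fix the pole $y\in M$ and write $G:=\cG(\cdot,y)$. The trajectories of $-\nabla G$ that issue from $y$ are the \emph{Green lines}. There is one, $\gamma_\theta$, for each initial direction $\theta\in\mathbb S^{n-1}$, and the normalized measure $d\theta$ on the sphere is called the \emph{Green measure}.

This paper is about the limit sets of the Green lines. The natural place to look for them is the Martin compactification, which is the one that represents the positive harmonic functions on $M$. Recall that a sequence $z_j$ leaving every compact set converges in this compactification exactly when the \emph{Martin kernels}
\[
K(x,z_j):=\frac{\cG(x,z_j)}{\cG(y,z_j)}
\]
converge for every $x\in M$.

Green lines were introduced by Brelot and Choquet~\cite{BC} to replace, in a general domain, the radii provided by the Riemann map. They proved that $G$ decreases to zero along almost every line, and that in a bounded Euclidean domain almost every line ends at a boundary point. Whether almost every Green line converges in the Martin compactification is the question known as the \emph{Brelot--Choquet problem}; see~\cite{Br} and~\cite[Chapter VI]{Ha83}.

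Functions with finite Dirichlet integral have limits along almost every Green line~\cite{Go}, and almost every line converges in the Kuramochi compactification~\cite{Ma}; see also~\cite{Ik,NS}. For the Martin compactification, the answer is affirmative when a boundary Harnack principle identifies it with the Euclidean closure, as happens in bounded Lipschitz, NTA and uniform domains~\cite{HW,JK,Ai}. Hasumi~\cite{Ha76,Ha83} gave an affirmative answer for Riemann surfaces of Parreau--Widom type, which in the regular case are those for which the critical values of $G$ have a finite sum. On surfaces of finite type, the whole phase portrait of $\nabla G$ was described by Enciso and Peralta-Salas~\cite{EP}, who also pointed out that infinite type is a very different matter. To our knowledge, the problem has remained open for general Euclidean domains, even in the plane.

The difficulty is that the Martin boundary of a general domain can be very different from its Euclidean boundary~\cite{An}. For instance, if $M$ is the complement of a closed subset of a hyperplane, there can be two minimal Martin points over a boundary point, one on each side~\cite{Be}. A Green line that converges in $\RR^n$ could then pass from one side to the other infinitely often, or drift through intermediate values of $K$ so slowly that no energy estimate detects it.

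Our way around this is summarized in the following principle, whose rigorous versions are Proposition~\ref{P.structure} and Lemma~\ref{L.irregular}:

\begin{principle}
Fix $x$ and a level $\beta$. At most of the scales at which both sets $\{K(x,\cdot)>\beta\}$ and $\{K(x,\cdot)<\beta\}$ matter, they look like the two sides of the nodal set of a harmonic function. Every other scale makes their harmonic measures more singular to each other. There is only a finite amount of mutual absolute continuity to lose, and it bounds the measure of the Green lines that can change their value of $K$.
\end{principle}

This leads to a solution of the problem in every dimension:

\begin{theorem}\label{T.main}
Let $M$ be any domain of $\RR^n$, $n\geq2$, or any Riemann surface of finite genus, that has a positive Green's function. Then, for every pole $y$, almost every Green line $\gamma_\theta$ converges to a minimal point $\zeta(\theta)$ of the Martin boundary. The image of the Green measure under $\zeta$ is the harmonic measure at $y$.
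\end{theorem}

What we actually prove is a local statement (Theorem~\ref{T.local}): if a bounded harmonic function $v$ vanishes on a portion of $\pd M$, then $v/G$ has a limit along almost every Green line that ends in that portion. Thus the boundary Harnack principle, which fails in general domains, survives in a qualitative form along the gradient flow.

Several ingredients come from earlier work. Lemma~\ref{L.area} is the length--area estimate that underlies~\cite{BC,Go}. The fact that two phases with proportional harmonic measures blow up to a harmonic function is due to Kenig and Toro~\cite{KT}. It was developed in~\cite{KPT} and extended to arbitrary domains in~\cite{TV,AMTV}, and the proof of Proposition~\ref{P.structure} follows the compactness argument of Tolsa and Volberg~\cite{TV}. Sums of square roots of measures of cubes, and a version of Lemma~\ref{L.sub}(ii), appear in Bourgain's work~\cite{Bo}. Shifted grids and stopping cubes are standard tools. The new points are the summability over \emph{all} bad scales, including the nondoubling ones, and its use to count trajectories.

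Section~\ref{S.lines} collects the basic properties of Green lines and deals with those that go to infinity. Section~\ref{S.local} contains two local estimates. In Section~\ref{S.phases} we describe a pair of subharmonic functions at a good scale. The bad scales are summed in Section~\ref{S.proof}, where Theorem~\ref{T.main} is proved. Section~\ref{S.remarks} gives an application to the Dirichlet problem and discusses surfaces of infinite genus.

\section{Green lines and their endpoints}\label{S.lines}

In this section we recall the facts about Green lines that we need, and locate their endpoints in an ambient space. For the potential theory used without comment we refer to~\cite{AG,Do}.

We parametrize each Green line by the value of $G$, so that $G(\gamma_\theta(t))=t$, and we traverse it in the direction of decreasing $t$. We will use two results of Brelot and Choquet~\cite{BC}:
\begin{enumerate}
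\item[(G1)] For almost every $\theta$, $\gamma_\theta(t)$ is defined for all $t>0$.
\item[(G2)] For each $t>0$, the image of $d\theta$ under $\theta\mapsto\gamma_\theta(t)$ is the measure $|\nabla G|\,dS$ on $\{G=t\}$, and this is the harmonic measure of $\{G>t\}$ at $y$.
\end{enumerate}
We discard the null set in (G1), and write $|E|$ for the outer Green measure of a set $E$ of lines.

\begin{lemma}\label{L.area}
If $f$ is locally Lipschitz on $M$ and $\tau>0$, then
\[
\int\bigg(\int_0^\tau\Big|\frac d{dt}f(\gamma_\theta(t))\Big|\,dt\bigg)^2d\theta\leq\tau\int_M|\nabla f|^2\,.
\]
In particular, the lines on which $f$ has oscillation at least $1$ within $\{G\leq\tau\}$ have measure at most $\tau\int_M|\nabla f|^2$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, the left side is at most $\tau\iint|\nabla f|^2|\nabla G|^{-2}\,dt\,d\theta$. By (G2) and the coarea formula, $dt\,d\theta$ is mapped to $|\nabla G|^2$ times the volume.
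\end{proof}

From now on $M$ is as in Theorem~\ref{T.main}. If $n\geq3$, we set $\Sigma:=\RR^n\cup\{\infty\}$. If $n=2$, we take a closed Riemann surface $\Sigma$ containing $M$, which exists because the genus is finite~\cite{Boc}. The boundary $\pd M$ is taken in $\Sigma$. A \emph{chart} is an open ball $O$ of radius at most $1$, in $\RR^n$ or in a holomorphic coordinate of $\Sigma$, whose closure does not contain $y$. Inside a chart we use the Euclidean metric. This is harmless when $n=2$, since Green lines and Dirichlet integrals are conformally invariant.

We say that a function on $M\cap O$ \emph{vanishes on the boundary} if it is bounded and tends to zero at all points of $\pd M\cap O$ outside a polar set. This is the case for $\cG(x,\cdot)$ if $x\notin\overline O$. If $h\geq0$ is subharmonic in $M\cap O$ and vanishes on the boundary, its extension by zero agrees on $M$, and almost everywhere in $O$, with a subharmonic function on $O$. (Consider $(h-\ep p)^+$, where $p>0$ is superharmonic and infinite on the polar set, and let $\ep\to0$.) We still denote this function by $h$. In particular, $\omega:=\Delta G$ is a nonnegative measure on $O$.

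\begin{proposition}\label{P.end}
Almost every Green line converges to a point $\xi(\theta)\in\pd M$. In each chart, the image of $d\theta$ under $\xi$ is bounded by $\omega$.
\end{proposition}

\begin{proof}
For the first claim, apply Lemma~\ref{L.area} to a countable family of smooth functions that separate the points of $\Sigma$, taken with compact support in $\RR^n$ if $n\geq3$. The limit is not in $M$ because $G\to0$. By (G2), the law of $\gamma_\theta(t)$ in $O$ is bounded by the measure $\Delta(G-t)^+$, which converges weakly to $\omega$ as $t\to0$.
\end{proof}

For $n\geq3$, the only point of $\pd M$ that may not lie in a chart is $\infty$. It can be handled directly:

\begin{proposition}\label{P.infinity}
Let $n\geq3$ and $x\in M$. Then $K(x,\cdot)$ has a limit along almost every Green line with $\xi(\theta)=\infty$.
\end{proposition}

\begin{proof}
Let $N$ be the Newtonian kernel. In $M$ we have $\cG(x,\cdot)=N(\cdot-x)-N*\omega_x$, where $\omega_x$ is a measure on $\pd M\cap\RR^n$ of mass $1-c_x\leq1$. Let $R_j:=\{2^j\leq|z|\leq2^{j+1}\}$, let $R_j^*:=R_{j-1}\cup R_j\cup R_{j+1}$, and let $\psi_j$ be the potential of $\omega_x|_{R_j^*}$. By dominated convergence,
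\[
\cG(x,\cdot)+\psi_j=(c_x+o(1))\,N\qquad\text{uniformly on }M\cap R_j\text{ as }j\to\infty\,.
\]
For large $j$ we have $G\leq\tau_j:=C2^{-j(n-2)}$ on $R_j$. Given $\ep>0$, the function $f:=\min\{\psi_j/(\ep\tau_j),1\}$ tends to zero at infinity and has Dirichlet integral at most $\omega_x(R_j^*)/(\ep\tau_j)$. By Lemma~\ref{L.area}, the lines that meet $R_j\cap\{\psi_j\geq\ep\tau_j\}$ and tend to $\infty$ have measure at most $\omega_x(R_j^*)/\ep$. This is summable in $j$, so $\cG(x,\cdot)/N\to c_x$ along almost every line tending to $\infty$. The same holds with $y$ in place of $x$, which proves the claim if $c_y>0$.

Suppose that $c_y=0$, and let $\ep>0$. Almost every line tending to $\infty$ crosses $R_j$ within $\{G\leq\ep\tau_j\}$ for all large $j$. For each $j$, the lines that do so have measure at most $C\ep$, by Lemma~\ref{L.area} applied to a radial cutoff. Hence the lines tending to $\infty$ form a null set.
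\end{proof}

\section{Local estimates near the boundary}\label{S.local}

Here we bound the measure of the Green lines that cross a ball in terms of the Riesz mass of a subharmonic function. If $B$ is a ball, $aB$ is the concentric ball with $a$ times its radius. Averages are denoted by $\avg$.

Let $h\geq0$ be subharmonic near the closure of a ball $B$ of radius $R$, and let $\mu:=\Delta h$. We write
\begin{equation}\label{riesz}
h=u-\psi\quad\text{in }B\,,
\end{equation}
where $u$ is the Poisson integral of $h|_{\pd B}$ and $\psi\geq0$ is the Green potential of $\mu$ in $B$.

\begin{lemma}\label{L.sub}
With constants that depend only on $n$:
\begin{enumerate}
\item[(i)] $\sup_{B/2}h\leq C\avg_{\pd B}h\leq C^2\inf_{B/2}u$. Moreover, $\int_B\psi\leq CR^2\mu(B)$ and $\int_B|\nabla\min\{\psi,a\}|^2\leq a\mu(B)$ for $a>0$.
\item[(ii)] If $h=0$ on a subset of $\frac12B$ of volume at least $\alpha\vol B$, then
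\[
R^{n-2}\avg_{\pd B}h\leq C\alpha^{-1}\mu(B)\,.
\]
\item[(iii)] If $\vol(B\cap\{h>0\})\leq\ep\vol B$, then $\mu(\frac14B)\leq C\ep\,\mu(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) consists of Harnack's inequality and two standard properties of Green potentials. For (ii), integrate the identity $u=\psi$ over the given subset and use (i). In (iii) we can assume that $\ep$ is small. Testing $\mu$ against a cutoff and using (i) and (ii), we get
\[
\mu(\tfrac14B)\leq CR^{-2}\int_{B/2}h\leq C\ep R^{n-2}\sup_{B/2}h\leq C\ep\,\mu(B)\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{L.count}
Suppose that $\overline B$ lies in a chart $O$ and that $h$ is locally Lipschitz in $M\cap B$. Let $\tau>0$ and $0<\alpha\leq1$, and consider the arcs of Green lines that lie in $O\cap\{G\leq\tau\}$ and have diameter at least $\alpha R$.
\begin{enumerate}
\item[(i)] The lines with such an arc meeting $\frac12B$ have measure at most $C_\alpha\tau R^{n-2}$.
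\item[(ii)] The lines with such an arc meeting $\frac12B\cap\{\psi\geq\alpha\tau\}$ have measure at most $C_\alpha\mu(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $\frac12B$ by $C_\alpha$ balls $B'$ of radius $\alpha R/10$ centered in $\frac12B$. Let $\chi$ be a cutoff that equals $1$ on $B'$ and is supported in $2B'$. Each arc that meets $B'$ also leaves $2B'$, so (i) follows from Lemma~\ref{L.area} with $f=\chi$. For (ii), take $f:=\chi\min\{\psi/(\alpha\tau),1\}$. By Lemma~\ref{L.sub}(i),
\[
\int|\nabla f|^2\leq\frac{2\mu(B)}{\alpha\tau}+\frac{C}{\alpha^3R^2\tau}\int_B\psi\leq\frac{C_\alpha\mu(B)}\tau\,.\qedhere
\]
\end{proof}

\section{The two-phase structure at regular scales}\label{S.phases}

This section does not involve Green lines. We consider three nonnegative subharmonic functions $h,g,h'$ on a ball $O\subset\RR^n$ of radius at most $1$. Their Riesz measures $\mu,\nu,\mu'$ are assumed to be finite, and are regarded as measures on $\RR^n$ carried by $O$. We also assume that
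\begin{equation}\label{triple}
hg=0\ \text{ a.e.}\,,\qquad h\leq h'\leq2h\,,\qquad\mu\leq\mu'\,.
\end{equation}
For a Borel set $E$ we put
\[
m(E):=\sqrt{\mu(E)\,\nu(E)}\,,\qquad m'(E):=\sqrt{\mu(E)\,\mu'(E)}\,.
\]
By Cauchy--Schwarz, both set functions are superadditive.

Let $A$ be a large power of $2$, to be fixed in terms of $n$. Let $\cD_0$ be the standard grid of half-open cubes of side $A^{-j}$, where $j\geq0$ is the \emph{generation}. For $1\leq i\leq2n$, let $\cD_i$ be its translate by $\frac i{2n+1}(1,\dots,1)$. If $Q\in\cD_0$ has center $x_Q$ and diameter $r_Q$, we set
\[
B_Q:=B(x_Q,r_Q)\,,\qquad W(Q):=m(10B_Q)\,,\qquad\cQ:=\{Q\in\cD_0:2AB_Q\subset O\}\,.
\]

A \emph{host} of $Q\in\cQ$ is a cube of one of the grids that lies two generations above $Q$ and contains $AB_Q$. Since $A$ and $2n+1$ are coprime, parallel faces of generation $j$ in different grids are at least $A^{-j}/(2n+1)$ apart. So, for large $A$, each coordinate direction prevents at most one grid from containing a host of $Q$. Hence \emph{any two cubes of $\cQ$ have hosts in a common grid}.

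Given an integer $k\geq5$ and a cube $P$ of any grid, we define
\[
d(P):=m(P)-\sum_qm(q)\geq0\,,
\]
where $q$ runs over the descendants of $P$ that lie $k$ generations below it. This measures how far $\mu$ and $\nu$ are from being proportional on $P$. Indeed, if $m(P)>0$ and $\eta:=\mu(P)/\nu(P)$, then
\begin{equation}\label{drop}
\sum_q\Big(\eta^{-1/4}\sqrt{\mu(q)}-\eta^{1/4}\sqrt{\nu(q)}\Big)^2=2\,d(P)\,.
\end{equation}
We let $D(Q)$ be the sum of $d(P)$ over the hosts of $Q$, and define $D'(Q)$ in the same way with $m'$ in place of $m$. In each grid the sum of $d(P)$ telescopes and is at most $k\,m(O)$. Each cube hosts boundedly many cubes, so
\begin{equation}\label{sumD}
\sum_{Q\in\cQ}\big(D(Q)+D'(Q)\big)<\infty\,.
\end{equation}

\begin{definition}
Let $\kappa>0$. A cube $Q\in\cQ$ is \emph{regular} if
\begin{align}
0<m(AB_Q)&\leq A^{n+1/2}\,m(100B_Q)\,,\label{R1}\\
D(Q)&\leq\kappa\,m(100B_Q)\,,\label{R2}
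\end{align}
and \emph{irregular} otherwise. A regular cube is \emph{steady} if $D'(Q)\leq\kappa\,\mu(100B_Q)$.
\end{definition}

For a regular cube $Q$ we set
\[
\eta_Q:=\frac{\mu(100B_Q)}{\nu(100B_Q)}\,,\qquad\lambda_Q:=\frac{\mu'(100B_Q)}{\mu(100B_Q)}\,,
\]
and we rescale the functions as
\[
\tilde h(w):=\frac{r_Q^{n-2}\,h(x_Q+r_Qw)}{\mu(100B_Q)}\,,\qquad\tilde g(w):=\frac{r_Q^{n-2}\,g(x_Q+r_Qw)}{\nu(100B_Q)}\,.
\]
The function $\tilde h'$ is defined with the same factor as $\tilde h$. The rescaled Riesz measures are $\tilde\mu,\tilde\nu,\tilde\mu'$, and $\BB_a:=B(0,a)$.

\begin{proposition}\label{P.structure}
There is $c_0=c_0(n)>0$ such that the following holds for all large $A$. Given $\ep>0$, there are $k$ and $\kappa$, depending only on $n,A,\ep$, such that for each regular cube $Q$ there is a harmonic function $H$ on $\BB_{A/4}$, with $|H|\leq A^3$, satisfying:
\begin{enumerate}
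\item[(i)] $\|\tilde h-H^+\|_{L^1(\BB_{A/4})}+\|\tilde g-H^-\|_{L^1(\BB_{A/4})}\leq\ep$.
\item[(ii)] If $w\in\BB_{50}$ and $H(w)=0$, then $\tilde\mu$ and $\tilde\nu$ give mass at least $c_0A^{-n}$ to $B(w,1/A)$.
\item[(iii)] If $w\in\BB_{50}$ and $H$ has no zeros in $B(w,1/A)$, then $|H(w)|\geq c_0A^{-2}$.
\item[(iv)] For every host $P$ of $Q$, $|\mu(P)/\nu(P)-\eta_Q|\leq\ep\,\eta_Q$.
\item[(v)] If $Q$ is steady, then $\|\tilde h'-\lambda_QH^+\|_{L^1(\BB_{A/4})}\leq\ep$, $1\leq\lambda_Q\leq2+\ep$, and $|\mu'(P)/\mu(P)-\lambda_Q|\leq\ep$ for every host $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take any sequence of triples satisfying~\eqref{triple} and of cubes that are regular for them, with $k\to\infty$ and $\kappa\to0$. It suffices to show that the conclusions hold along a subsequence. In this proof, $C$ and $c$ depend only on $n$.

We normalize so that $x_Q=0$ and $r_Q=1$, choose a host $P$, and set $\eta:=\mu(P)/\nu(P)$. Let $\hat h,\hat\mu$ be $h,\mu$ divided by $\eta^{1/2}m(\BB_{100})$, and let $\hat g,\hat\nu$ be $g,\nu$ divided by $\eta^{-1/2}m(\BB_{100})$. By~\eqref{drop} and~\eqref{R2},
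\begin{equation}\label{close}
\sum_q\Big(\sqrt{\hat\mu(q)}-\sqrt{\hat\nu(q)}\Big)^2\leq2\kappa\,.
\end{equation}
Let $E\subset\BB_A$ be the union of the cubes $q$ that meet $B:=\BB_{A-1}$. Then $\sqrt{\hat\mu(E)}-\sqrt{\hat\nu(E)}\to0$ by~\eqref{close}, and $\hat\mu(E)\hat\nu(E)\leq A^{2n+1}$ by~\eqref{R1}. So both masses are at most $A^{n+1/2}+o(1)$, and~\eqref{close} gives $\sum_{q\subset E}|\hat\mu(q)-\hat\nu(q)|\to0$. The diameters of the cubes $q$ tend to zero. Hence, along a subsequence, $\hat\mu$ and $\hat\nu$ converge weakly in $B$ to the same measure $\sigma$. As $\hat\mu(\BB_{100})\hat\nu(\BB_{100})=1$,
\[
\sigma(\overline{\BB}_{100})\geq1\,,\qquad\sigma(B)\leq A^{n+1/2}\,.
\]

One of the functions $\hat h,\hat g$ vanishes on at least half of $\frac12B$. We can assume that it is always the same one, say $\hat g$. By Lemma~\ref{L.sub}(ii) it is bounded in $L^1(B)$, so a subsequence converges in $L^1_{\rm loc}(B)$ to some $g_\infty\geq0$ with $\Delta g_\infty=\sigma$. Since $\sigma(\frac12B)>0$, $g_\infty$ is positive on a subset of $\frac12B$ of positive volume. Therefore $\hat h$ vanishes on subsets of $\frac12B$ whose volume is bounded below. By the same argument, $\hat h\to h_\infty\geq0$ with $\Delta h_\infty=\sigma$. Now $H:=h_\infty-g_\infty$ is harmonic in $B$ and $h_\infty g_\infty=0$. Thus
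\[
h_\infty=H^+\,,\qquad g_\infty=H^-\,,\qquad\sigma=\Delta H^+=\Delta H^-\,.
\]

The measure $\sigma$ lives on the zero set of $H$. It does not charge sets of zero $(n-1)$-dimensional measure, because $H^+$ is locally Lipschitz. As $H\not\equiv0$ is harmonic, its zero set meets $\pd\BB_{100}$ in such a set. Hence $\hat\mu(\BB_{100})$ and $\hat\nu(\BB_{100})$ have the same limit, which must be $1$. This gives (i). It also gives (iv), since the host was arbitrary.

Let $H(w)=0$ and $\overline{B(w,\rho)}\subset B$. The functions $H^+$ and $H^-$ have the same average on $\pd B(w,\rho)$, and Lemma~\ref{L.sub}(ii) applies to one of them. So
\begin{equation}\label{upper}
\rho^{n-2}\avg_{\pd B(w,\rho)}|H|\leq C\sigma(B(w,\rho))\,.
\end{equation}
Choosing a zero $w\in\overline{\BB}_{100}$ and $\rho=A/2$, we get $|H|\leq CA^{5/2}\leq A^3$ on $\BB_{A/4}$. Consequently $|\nabla^3H|\leq CA^{-1/2}$ on $\BB_{200}$. On the other hand, $\sup_{\BB_{200}}|H|\geq c$ because $\sigma(\overline{\BB}_{100})\geq1$. For large $A$, Taylor's formula then shows that $\sum_{j\leq2}|\nabla^jH(w)|\geq c$ at every $w\in\BB_{50}$. By the Cauchy estimates,
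\begin{equation}\label{lower}
\avg_{\pd B(w,\rho)}|H|\geq c\rho^2\qquad\text{for }w\in\BB_{50}\,,\ \rho\leq1\,.
\end{equation}
If $H$ has no zeros in $B(w,\rho)$, this average is $|H(w)|$, which proves (iii). If $H(w)=0$, then \eqref{upper} and~\eqref{lower} yield $\sigma(B(w,\frac1{2A}))\geq cA^{-n}$. Testing against translates of a fixed cutoff and using the $L^1$ convergence, we obtain (ii) uniformly in $w$.

Finally, suppose that the cubes are steady and let $\lambda:=\mu'(P)/\mu(P)\geq1$. The analog of~\eqref{drop} for $m'$ gives
\[
\sum_q\Big(\lambda^{1/4}\sqrt{\tilde\mu(q)}-\lambda^{-1/4}\sqrt{\tilde\mu'(q)}\Big)^2\leq2\kappa\,.
\]
Since $\tilde h'\leq2\tilde h$, the measures $\tilde\mu'$ are locally bounded in $B$. As $\tilde\mu(\BB_{100})=1$, it follows that $\lambda$ is bounded. Along a subsequence, $\lambda\to\lambda_\infty$ and $\tilde h'\to h'_\infty$, where $0\leq h'_\infty\leq2H^+$ and, as before, $\Delta h'_\infty=\lambda_\infty\sigma$. The function $h'_\infty-\lambda_\infty H^+$ is harmonic in $B$ and vanishes on the nonempty open set $\{H<0\}$, so it is zero. Thus $\lambda_\infty\leq2$ and $\lambda_Q=\tilde\mu'(\BB_{100})\to\lambda_\infty$, and (v) follows.
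\end{proof}

We now fix $A=A(n)$ so large that the proposition holds and $c_0A^{1/2}\geq1$. The number $\ep\leq1/200$ will be chosen small in terms of $n$ only, and it determines $k$ and $\kappa$. Unless we say otherwise, constants $C$ depend only on $n$, and in particular not on $\ep$.

For each regular cube $Q$ we fix a function $H$ as above. We denote by $Z_Q$ its zero set, transported back to the original coordinates. A \emph{bulk cube} of $Q$ is a cube $S\in\cD_0$, two generations below $Q$, with
\[
x_S\in10B_Q\qquad\text{and}\qquad\dist(x_S,Z_Q)\geq2r_Q/A\,.
\]
Bulk cubes belong to $\cQ$. In them one of the two phases is very thin:

\begin{corollary}\label{C.bulk}
Let $Q$ be regular and let $\ep$ be small.
\begin{enumerate}
\item[(i)] Let $B\subset50B_Q$ be a ball of radius at least $r_Q/A^2$ with $\dist(B,Z_Q)\geq r_Q/A$. If $H>0$ on it, then $\vol(B\cap\{g>0\})\leq C\ep\vol B$. If $H<0$, the same holds for $h$. In both cases $m(\frac14B)\leq C\sqrt\ep\,m(B)$.
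\item[(ii)] Every bulk cube $S$ of $Q$ is irregular, and
\[
\eta_Q^{-1/2}\mu(5B_S)+\eta_Q^{1/2}\nu(5B_S)\leq4\big(D(Q)+W(S)\big)\,.
\]
\item[(iii)] If $Q$ is steady, then $\mu'(5B_S)\leq CD'(Q)+C\eta_Q^{1/2}\big(D(Q)+W(S)\big)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $H>0$ on $B$. Almost everywhere on $B\cap\{g>0\}$ we have $h=0$, so there $|\tilde h-H^+|\geq c_0A^{-2}$. The volume bound follows from Proposition~\ref{P.structure}(i), and the bound for $m$ from Lemma~\ref{L.sub}(iii). The case $H<0$ is symmetric.

Taking $B=AB_S$ we get $m(100B_S)\leq C\sqrt\ep\,m(AB_S)$, so $S$ violates~\eqref{R1} when $\ep$ is small. Take a host $P$ of $Q$ and let $E$ be the union of the cubes $q$ that meet $5B_S$, so that $5B_S\subset E\subset10B_S$. Expanding the squares in~\eqref{drop} that correspond to $E$,
\[
\eta^{-1/2}\mu(E)+\eta^{1/2}\nu(E)\leq2d(P)+2\sum_{q\subset E}m(q)\leq2D(Q)+2W(S)\,.
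\]
Together with Proposition~\ref{P.structure}(iv), this gives (ii). The same computation for $m'$, where the ratio $\mu'(P)/\mu(P)$ lies in $[1,3]$, gives $\mu'(E)\leq CD'(Q)+C\sqrt{\mu(E)\mu'(E)}$. Hence $\mu'(E)\leq CD'(Q)+C\mu(E)$, and (iii) follows.
\end{proof}

\section{Summability of the bad scales and convergence along Green lines}\label{S.proof}

We can now prove the local form of the main theorem.

\begin{theorem}\label{T.local}
Let $O$ be a chart and let $v$ be a harmonic function on $M\cap O$ that vanishes on the boundary. Then $v/G$ has a limit in $[-\infty,\infty]$ along almost every Green line with $\xi(\theta)\in O$.
\end{theorem}

It helps to see first how the argument goes in a model case. Suppose that $v/G$ takes values below $\beta$ and above $\beta+2\delta$ along a line. Consider
\begin{equation}\label{hgh}
h:=U^+\,,\qquad g:=U^-\,,\qquad h':=h+(U-\delta G)^+\,,
\end{equation}
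with $U:=v-\beta G$. If $\mu'$ were exactly a multiple $\lambda\mu$ of $\mu$, then $h'-\lambda h$ would be harmonic in $O$. It vanishes on the open set where $U<0$, so it would vanish identically. This is absurd, since $h'/h=1$ where $U=\delta G$ and $h'/h=3/2$ where $U=2\delta G$.

In general we compare these two values of $h'/h$ through two chains of cubes, and we show that a line for which the comparison breaks down lies in one of a summable family of exceptional sets. The summability comes from two lemmas, which we prove afterwards. They use the following notion. Let $c_1:=c_0A^{-n}$. A cube $P$ of any grid is \emph{doubling} if $m(P)>0$ and
\[
\mu(3P)\leq c_1^{-2}\mu(P)\,,\qquad\nu(3P)\leq c_1^{-2}\nu(P)\,,
\]
where $3P$ is the concentric cube with three times the side.

\begin{proof}[Proof of Theorem~\ref{T.local}]
By shrinking $O$, we can assume that all the Riesz measures below are finite.

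\subsubsection*{Reduction}
The extensions of $(v-\beta G)^\pm$ by zero are subharmonic in $O$, and $\Delta v$ is a signed measure. By the differentiation theorem for Radon measures~\cite[Chapter 2]{Mat}, at $\omega$-almost every point $\xi$ the measures $\Delta v$ and $\Delta(v-\beta G)^\pm$, with $\beta$ rational, have finite derivatives with respect to $\omega$. By Proposition~\ref{P.end}, this holds at the endpoint of almost every line that ends in $O$. Let $f(\xi)$ be the derivative of $\Delta v$.

Suppose that $v/G$ has no limit along such a line. Then there are rational numbers $\beta\neq f(\xi)$ and $\delta>0$ such that $[\beta-2\delta,\beta+2\delta]$ lies strictly between its lower and upper limits. Set $U:=v-\beta G$ if $\beta>f(\xi)$, and $U:=\beta G-v$ otherwise. Define $h,g,h'$ by~\eqref{hgh}; they satisfy~\eqref{triple}. The derivative of $\nu-\mu$ with respect to $\omega$ at $\xi$ is $|\beta-f(\xi)|>0$, and that of $\mu$ is finite. So for some integer $L\geq1$,
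\begin{equation}\label{dominant}
\mu(B(\xi,r))\leq L\,\nu(B(\xi,r))\quad\text{for all small }r\,.
\end{equation}
Moreover, along the line,
\begin{equation}\label{osc}
\liminf U/G<0\,,\qquad\limsup U/G>2\delta\,.
\end{equation}
There are countably many choices of $U$, $\delta$ and $L$. Hence it suffices to fix them and show that the lines satisfying~\eqref{dominant} and~\eqref{osc} form a null set.

\subsubsection*{Exceptional sets}
For $Q\in\cQ$, let $\tau_Q:=\delta^{-1}\sup_{2B_Q}h$. An arc of a Green line is \emph{$Q$-admissible} if it lies in $O\cap\{G\leq\tau_Q\}$ and has diameter at least $A^{-4}r_Q$. Let $\psi_Q$ and $\psi'_Q$ be the potentials in the decomposition~\eqref{riesz} of $h$ and $h'$ in $5B_Q$. Let $\alpha>0$ be a small number, depending only on $n$ and $\delta$. We denote by $E_1(Q)$, $E_2(Q)$ and $E_3(Q)$ the sets of lines with a $Q$-admissible arc that meets, respectively,
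\[
2B_Q\,,\qquad2B_Q\cap\{\psi_Q\geq\alpha\tau_Q\}\,,\qquad2B_Q\cap\{\psi'_Q\geq\alpha\tau_Q\}\,.
\]
By Lemma~\ref{L.count},
\begin{equation}\label{E}
|E_1(Q)|\lesssim\tau_Qr_Q^{n-2}\,,\qquad|E_2(Q)|\lesssim\mu(5B_Q)\,,\qquad|E_3(Q)|\lesssim\mu'(5B_Q)\,.
\end{equation}
Here and below, the constants implicit in $\lesssim$ may depend on $n$, $\delta$ and $L$. If $Q$ is regular, Proposition~\ref{P.structure}(i) and the sub-mean value inequality give $\sup_{\BB_3}\tilde h\leq C$, so
\begin{equation}\label{E1}
|E_1(Q)|\lesssim\mu(100B_Q)\,.
\end{equation}

Call two cubes \emph{close} if their generations differ by at most $3$ and their distance is at most $100$ times the larger diameter. Let $\cS,\cS'$ be the families given by Lemma~\ref{L.stop}. For $Q\in\cQ$, let $b(Q)$ be the sum of the following quantities, over the cubes close to $Q$ (including $Q$ itself):
\begin{itemize}
\item $D(Q')+D'(Q')$, for $Q'\in\cQ$;
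\item $W(Q')$, for irregular $Q'\in\cQ$;
\item $m(P)$ for $P\in\cS$, and $m'(P)$ for $P\in\cS'$.
\end{itemize}
Each cube is close to boundedly many cubes. So $\sum_Qb(Q)<\infty$, by~\eqref{sumD} and Lemmas~\ref{L.irregular} and~\ref{L.stop}.

We call $E_l(Q)$ \emph{small} if $|E_l(Q)|\leq\Lambda\,b(Q)$, where $\Lambda=\Lambda(n,\delta,L)$ is larger than all the implicit constants that appear below. By the Borel--Cantelli lemma, almost every line belongs to only finitely many small sets. We take a line $\gamma$ with this property that satisfies~\eqref{dominant} and~\eqref{osc}, and derive a contradiction.

\subsubsection*{The chains of cubes}
By~\eqref{osc}, there are points $z_0\in\gamma$, arbitrarily far along the line, at which $U/G=2\delta$. Let $z_1$ be the first subsequent point at which $U/G=\delta$. Then
\begin{equation}\label{warm}
G\leq h/\delta\ \text{ on the arc from $z_0$ to $z_1$}\,,\qquad\frac{h'(z_0)}{h(z_0)}=\frac32\,,\qquad\frac{h'(z_1)}{h(z_1)}=1\,.
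\end{equation}
Let $\Gamma$ be the part of $\gamma$ from $z_0$ onward, and let $\rho$ be its diameter. Let $Q_3$ be the smallest cube of $\cD_0$ that contains $z_0$ and has diameter at least $\rho$, and let $Q_2,Q_1,Q_0$ be its successive ancestors. Fix $z\in\{z_0,z_1\}$. For $j\geq4$, let $Q_j$ be the cube of $\cD_0$ that contains $z$ and lies $j$ generations below $Q_0$. We abbreviate $B_j:=B_{Q_j}$, and similarly for $r_j,\eta_j,\lambda_j$. Then $|z-x_{Q_j}|\leq\frac32r_j$ for all $j$, and the first four cubes do not depend on the choice of $z$.

We take $z_0$ so far along $\gamma$ that all these cubes are in $\cQ$, that~\eqref{dominant} holds for $r\leq102\,r_0$, and that $\gamma$ lies in no small set $E_l(Q)$ with $r_Q\leq r_0$.

We claim that \emph{for every $j$, $\gamma$ has a $Q_j$-admissible arc through $z$}. In particular, $\gamma\in E_1(Q_j)$. Recall that $G$ decreases along $\gamma$. If $j\leq3$, then $\overline\Gamma\subset2B_j$ and $\rho>A^{-4}r_j$, so $\Gamma$ itself is admissible by~\eqref{warm}. Let $j\geq4$, so that $r_j<\rho$. If $z_0\in B(z,r_j)$, then $z_0\in2B_j$ and $\Gamma$ is again admissible. Otherwise there is a point $z'$ between $z_0$ and $z$ with $|z'-z|=r_j$. It lies in $2B_j$, so the arc from $z'$ to $z$ is admissible by~\eqref{warm}.

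Next we show that \emph{$Q_0,\dots,Q_3$ are regular}. Let $j\leq3$. By~\eqref{osc}, $\Gamma$ contains a point where $h=0$. By Lemma~\ref{L.sub}(i), $\psi_{Q_j}\geq c\,\delta\tau_{Q_j}$ at that point, with $c=c(n)$. So $\gamma\in E_2(Q_j)$ if $\alpha\leq c\delta$. The endpoint $\xi$ lies in $2B_j$, so~\eqref{dominant} gives
\[
\mu(5B_j)\leq\mu(B(\xi,7r_j))\leq L\,\nu(10B_j)\,.
\]
Hence $\mu(5B_j)\leq\sqrt L\,W(Q_j)$. If $Q_j$ were irregular, $E_2(Q_j)$ would be small, which is excluded.

In the same way $\mu(100B_2)\leq L\,\nu(104B_2)$. Since $\nu(104B_2)\leq C\nu(100B_2)$ by Proposition~\ref{P.structure}(i), we get
\begin{equation}\label{eta2}
\eta_2\leq CL\,.
\end{equation}

Let $J$ be the first index such that either $Q_J$ is irregular or $Q_{J+2}$ is a bulk cube of $Q_J$. It exists because $g$ vanishes near $z$, so that $Q_j$ is irregular for large $j$. As bulk cubes are irregular, $J\geq2$. If $j<J$, there is a point of $Z_{Q_j}$ within distance $2r_{j+1}$ of $x_{Q_{j+2}}$, hence within $4r_{j+1}$ of $x_{Q_{j+1}}$. By Proposition~\ref{P.structure}(ii),
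\begin{equation}\label{step}
\mu(10B_{j+1})\geq c_1\mu(100B_j)\,,\qquad\nu(10B_{j+1})\geq c_1\nu(100B_j)\qquad\text{for }j<J\,.
\end{equation}

\subsubsection*{Control of the ratios}
Every regular cube $Q_j$ is steady. Otherwise $\mu(100B_j)\leq D'(Q_j)/\kappa$, and $E_1(Q_j)$ would be small by~\eqref{E1}. We claim that
\begin{equation}\label{ratios}
\eta_j\leq2\eta_2\quad\text{and}\quad|\lambda_j-\lambda_2|\leq\tfrac1{20}\qquad\text{whenever $2\leq j\leq J$ and $Q_j$ is regular.}
\end{equation}

Suppose not, and let $j$ be the first index for which this fails. Take hosts $P_2$ of $Q_2$ and $P_j$ of $Q_j$ in a common grid. Both contain $z$, so $P_j\subsetneq P_2$. Both are doubling: for $i\in\{2,j\}$ we have $3P_i\subset100B_{i-2}$ and $10B_i\subset P_i$, and we can use~\eqref{step} twice. By parts (iv) and (v) of Proposition~\ref{P.structure} and the bound $\ep\leq1/200$, one of the ratios $\mu/\nu$, $\mu'/\mu$ changes by a factor larger than $1.011$ from $P_2$ to $P_j$.

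Lemma~\ref{L.stop} now yields a doubling cube $P\in\cS\cup\cS'$ with $P_j\subset P\subsetneq P_2$. It lies two generations above $Q_i$ for some $3\leq i\leq j$, and it contains $z$, so $100B_i\subset3P$. By~\eqref{step} and doubling,
\[
\mu(100B_{i-1})\leq C\mu(P)\leq Cm'(P)\,,\qquad\nu(100B_{i-1})\leq C\nu(P)\,.
\]
Since $\eta_{i-1}\leq2\eta_2\leq CL$, we also have
\[
\mu(100B_{i-1})=\eta_{i-1}^{1/2}\,m(100B_{i-1})\lesssim m(P)\,.
\]
Whichever family $P$ belongs to, \eqref{E1} shows that $E_1(Q_{i-1})$ is small. This contradiction proves~\eqref{ratios}.

It follows that $Q_J$ is regular. Otherwise $J\geq4$, and \eqref{eta2}, \eqref{step} and~\eqref{ratios} give
\[
\mu(100B_{J-1})\lesssim m(100B_{J-1})\lesssim W(Q_J)\,,
\]
so that $E_1(Q_{J-1})$ would be small.

\subsubsection*{Conclusion}
Thus $Q_J$ is steady, $\eta_J\leq CL$, and $S:=Q_{J+2}$ is a bulk cube of $Q_J$. By Corollary~\ref{C.bulk},
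\begin{equation}\label{bulkmass}
\mu(5B_S)\leq\mu'(5B_S)\lesssim b(S)\,.
\end{equation}
So $E_2(S)$ and $E_3(S)$ are small and do not contain $\gamma$. As $\gamma$ has an $S$-admissible arc through $z$, we deduce that
\begin{equation}\label{psi}
\psi_S(z)<\alpha\tau_S\,,\qquad\psi'_S(z)<\alpha\tau_S\,.
\end{equation}

Let $H$ be the harmonic function attached to $Q_J$. It has constant sign on $AB_S$. If it were negative there, $h$ would vanish on most of $\frac52B_S$, by Corollary~\ref{C.bulk}(i). Then $\tau_Sr_S^{n-2}\lesssim\mu(5B_S)$ by Lemma~\ref{L.sub}, and $E_1(S)$ would be small by~\eqref{bulkmass}. Hence $H>0$ on $AB_S$.

The harmonic function $h+\psi_S$ majorizes $h$ in $5B_S\supset B(z,r_S)$, so
\[
h(z)\leq\avg_{B(z,r_S)}h\leq h(z)+\psi_S(z)\,,
\]
and the same holds for $h'$ and $\psi'_S$. We rescale as prescribed by $Q_J$, and denote the image of $z$ by $\tilde z$. By parts (i) and (v) of Proposition~\ref{P.structure}, the two averages become $H(\tilde z)$ and $\lambda_JH(\tilde z)$ up to an error $C\ep$. The rescaled value of $\tau_S$ is at most $C/\delta$. So~\eqref{psi} gives
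\[
|\tilde h(\tilde z)-H(\tilde z)|+|\tilde h'(\tilde z)-\lambda_JH(\tilde z)|\leq C(\ep+\alpha/\delta)\,,
\]
with $C=C(n)$. Moreover, $H(\tilde z)\geq c_0A^{-2}$ by Proposition~\ref{P.structure}(iii). If $\ep$ and $\alpha/\delta$ are small in terms of $n$, we obtain $|h'(z)/h(z)-\lambda_J|\leq1/20$. Then, by~\eqref{ratios},
\[
\bigg|\frac{h'(z)}{h(z)}-\lambda_2\bigg|\leq\frac1{10}\,.
\]
This holds for $z=z_0$ and for $z=z_1$ with the same $\lambda_2$, contradicting~\eqref{warm}.
\end{proof}

The two lemmas hold for any triple as in Section~\ref{S.phases}. The first is the main estimate, as it controls all the irregular cubes, whether or not they satisfy~\eqref{R1}.

\begin{lemma}\label{L.irregular}
If $\ep$ is small enough in terms of $n$, the sum of $W(Q)$ over all irregular cubes $Q\in\cQ$ is finite.
\end{lemma}

\begin{proof}
Let $T_N$ be the sum over the irregular cubes of generation at most $N$. The balls $10B_Q$ of a single generation have bounded overlap, so by Cauchy--Schwarz
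\begin{equation}\label{onegen}
T_{N+1}\leq T_N+Cm(O)<\infty\,.
\end{equation}
We split the irregular cubes $Q$ into four classes. The parent of $Q$ is denoted by $\widehat Q$.

First, suppose that $\widehat Q\notin\cQ$. Then $2Ar_Q\leq\dist(x_Q,\pd O)\leq3A^2r_Q$, so the balls $10B_Q$ in this class have bounded overlap. They contribute at most $Cm(O)$.

Second, suppose that $Q$ satisfies~\eqref{R1}. Then it violates~\eqref{R2}, so $W(Q)\leq D(Q)/\kappa$. The total contribution is finite by~\eqref{sumD}.

Third, suppose that $Q$ violates~\eqref{R1} and that $\widehat Q\in\cQ$ is irregular. Since $AB_Q\subset2B_{\widehat Q}$,
\[
W(Q)\leq A^{-n-1/2}m(AB_Q)\leq A^{-n-1/2}W(\widehat Q)\,.
\]
Each cube has $A^n$ children, so this class contributes at most $A^{-1/2}T_N$ to $T_N$.

Finally, suppose that $Q$ violates~\eqref{R1} and that $\widehat Q$ is regular. Then $Z_{\widehat Q}$ does not meet $50B_Q$. If it did, Proposition~\ref{P.structure}(ii) would give
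\[
m(100B_Q)\geq c_0A^{-n}m(100B_{\widehat Q})\geq A^{-n-1/2}m(AB_Q)\,,
\]
with the middle term positive, and this is~\eqref{R1}. Hence the cubes $S$ of the next generation that meet $40B_Q$ are bulk cubes of $\widehat Q$, and in particular they are irregular. Using parts (i) and (ii) of Corollary~\ref{C.bulk}, and the inequality $2m\leq\eta^{-1/2}\mu+\eta^{1/2}\nu$ with $\eta=\eta_{\widehat Q}$, we find
\[
W(Q)\leq C\sqrt\ep\,m(40B_Q)\leq C\sqrt\ep\sum_S\big(D(\widehat Q)+W(S)\big)\,.
\]
There are at most $C$ cubes $S$ for each $Q$, and at most $C$ cubes $Q$ for each $S$. So this class contributes at most $C\sqrt\ep\,(T_{N+1}+\sum_{Q\in\cQ}D(Q))$.

Adding up and using~\eqref{onegen}, we get $T_N\leq C'+(A^{-1/2}+C\sqrt\ep)\,T_N$. Here $C'$ is finite and independent of $N$, and $C$ depends only on $n$. For small $\ep$ the last term can be absorbed, so $T_N$ is bounded.
\end{proof}

The second lemma accounts for the changes of the ratios that build up slowly over many scales.

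\begin{lemma}\label{L.stop}
There are families $\cS,\cS'$ of doubling cubes with
\[
\sum_{P\in\cS}m(P)+\sum_{P\in\cS'}m'(P)<\infty
\]
and with the following property. Let $P_1\subsetneq P_0$ be doubling cubes of the same grid on which the values of $\mu/\nu$ (respectively, $\mu'/\mu$) differ by a factor larger than $1.011$. Then some cube $P$ of that grid with $P_1\subset P\subsetneq P_0$ belongs to $\cS$ (respectively, $\cS'$).
\end{lemma}

\begin{proof}
We construct $\cS$ in each grid; the construction of $\cS'$ is identical. Let $s:=1.005$. We start by selecting the maximal doubling cubes. Given a selected cube $P$, we select the maximal doubling cubes $P_l\subsetneq P$ on which $\mu/\nu$ differs from $\eta:=\mu(P)/\nu(P)$ by a factor of at least $s$. They are disjoint, so
\[
m(P)=\tfrac12\big(\eta^{-1/2}\mu(P)+\eta^{1/2}\nu(P)\big)\geq\tfrac12\big(s^{1/2}+s^{-1/2}\big)\sum_lm(P_l)\,.
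\]
Thus the total weight of the successive layers decays geometrically. The ratio on any doubling cube is within a factor $s$ of the ratio on the smallest selected cube that contains it. If no selected cube $P$ satisfies $P_1\subset P\subsetneq P_0$, that smallest cube is the same for $P_0$ and $P_1$. Their ratios then differ by a factor of at most $s^2<1.011$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Let $x$ range over a countable dense subset of $M$. For each $x$, cover $\pd M$ (minus the point $\infty$ if $n\geq3$) by countably many charts whose closures do not contain $x$, and apply Theorem~\ref{T.local} to $v=\cG(x,\cdot)$. By Propositions~\ref{P.end} and~\ref{P.infinity}, along almost every line $K(x,\gamma_\theta(t))$ has a limit as $t\to0$ for all these $x$. The functions $K(\cdot,z)$ are positive and harmonic off $z$, and equal $1$ at $y$. By Harnack's inequality, $K(\cdot,\gamma_\theta(t))$ converges locally uniformly to a harmonic function. That is, $\gamma_\theta$ converges to a point $\zeta(\theta)$ of the Martin boundary.

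Let $X$ be Brownian motion in $M$ started at $y$, and let $X_{(t)}$ be its position when it first reaches $\{G=t\}$. As $t\to0$, $X_{(t)}$ converges almost surely to a minimal point of the Martin boundary, whose law is the harmonic measure~\cite{Do}. By (G2), $X_{(t)}$ and $\gamma_\theta(t)$ have the same law for each $t$. Hence so do their limits.
\end{proof}

\section{Applications and remarks}\label{S.remarks}

We close with a consequence for the boundary values of harmonic functions and with a comment on the role of the genus.

\subsection*{The Dirichlet problem and the gradient flow}
The Green lines, together with the pole, make up the basin of attraction of $y$ for the field $\nabla G$. On a surface of finite type this is the disk in the decomposition of~\cite{EP}. Theorem~\ref{T.main} says that, in any domain, the radii of this basin parametrize almost all of the Martin boundary. They also recover the boundary data of harmonic functions:

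\begin{corollary}
Let $M$ be as in Theorem~\ref{T.main} and let $1\leq p<\infty$. Let $f$ be a function on the Martin boundary that is in $L^p$ with respect to harmonic measure, and let $u$ be the solution of the Dirichlet problem with data $f$. Then
\[
\lim_{t\to0}\int\big|u(\gamma_\theta(t))-f(\zeta(\theta))\big|^p\,d\theta=0\,.
\]
\end{corollary}

\begin{proof}
By (G2) and Jensen's inequality, the norm of $u(\gamma_\theta(t))$ in $L^p(d\theta)$ is at most that of $f$. By Theorem~\ref{T.main}, $f\circ\zeta$ has the same norm as $f$. So we can assume that $f$ is continuous, and extend it continuously to the Martin compactification. Then $(u-f)(X_{(t)})\to0$ almost surely and boundedly, so $(u-f)(\gamma_\theta(t))\to0$ in $L^p(d\theta)$. Finally, $f(\gamma_\theta(t))\to f(\zeta(\theta))$ for almost every $\theta$ by Theorem~\ref{T.main}.
\end{proof}

This is convergence in the mean. We do not prove that bounded harmonic functions converge pointwise along almost every Green line.

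\subsection*{Surfaces of infinite genus}
The genus was used only to place the ends of $M$ in Euclidean charts. On an arbitrary hyperbolic Riemann surface, a planar end has a neighborhood that is bounded by an analytic Jordan curve and, by Koebe's theorem, embeds conformally in the sphere. There $\cG(x,\cdot)$ vanishes on the boundary in the sense of Section~\ref{S.lines}, because it is the limit of the Dirichlet Green's functions of an exhaustion. The proofs of Proposition~\ref{P.end} and Theorem~\ref{T.local} then apply without change. Hence almost every Green line that tends to a planar end converges in the Martin compactification. The method gives no information about the lines that tend to an end accumulated by handles.

\end{document}
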